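\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
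\newcommand{\cT}{\mathcal{T}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{Airy and massive free field limits\\ of geometrically area-tilted line ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The level curves of a low-temperature random surface above a wall are modelled by
infinitely many non-intersecting Brownian lines, the $i$th of which carries an
area tilt proportional to $\lambda^{i-1}$. With equal tilts the system is
determinantal, and its top lines converge to the Airy line ensemble as more lines
are added. For $\lambda>1$ this structure is lost. Ganguly and Winstein
\cite{GW} recently proved that correlations decay exponentially when $\lambda$ is
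large, and predicted a correlation length of order $(\lambda-1)^{-1/3}$ when
$\lambda$ is close to $1$.

We find the scaling limits of the infinite ensemble as $\lambda\downarrow1$. After
subtracting $\fc(\lambda-1)^{-2/3}$, with $\fc$ explicit, it converges to the Airy
line ensemble at a polynomial rate. In particular the top line has Tracy--Widom
fluctuations. On the time scale $(\lambda-1)^{-1/3}$, the fluctuations of the whole
stack converge to a Gaussian free field with a position-dependent mass. The
spectral gap, which is also the exact rate of correlation decay for the top line,
is asymptotic to $\omega_1(\lambda-1)^{1/3}$, where $\omega_1^2$ is the lowest
eigenvalue of an explicit Sturm--Liouville operator. The proofs rest on a rigidity
estimate, obtained by comparing the energy with that of free fermions in a
self-consistent potential and iterating over the depth in the stack.
\end{abstract}

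\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Many random surfaces and growth models can be encoded by families of
non-intersecting curves. The object expected at the edge of such a family is the
Airy line ensemble \cite{PS,CH}, whose top line has the GUE Tracy--Widom law at
each time. Deep inside the family one expects a Gaussian free field. Both
predictions are best understood when the curves are identically distributed before
they are conditioned to avoid each other, since the Karlin--McGregor formula then
provides determinants. This paper concerns a model in which every curve has a
different weight.

\subsection{Level curves and geometric area tilts}

A low-temperature solid-on-solid surface above a wall forms a stack of nested level
lines. Each is pushed towards the boundary by an area term, whose strength grows by
a constant factor from one line to the next \cite{CLMST}. Caputo, Ioffe and Wachtel
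\cite{CIW1,CIW2} introduced a Brownian model of this stack, the
\emph{$\lambda$-tilted line ensemble} $\X=(X^1>X^2>\cdots)$, where $\lambda>1$ is
the ratio of consecutive tilts. Its uniqueness, tails and Gibbs states were studied
in \cite{DLZ,CG,BCG}, and it is the scaling limit of area-tilted random walks
\cite{HKS}. No formula for its law is known.

The case $\lambda=1$ is very different. The $n$-line system is then determinantal
\cite{IVW}. Its top line rises to height of order $n^{2/3}$, and the ensemble seen
from that height converges to the Airy line ensemble \cite{FSh,DS}.

\subsubsection*{The question of $\lambda$ close to $1$}

Correlations in the Airy line ensemble decay like $t^{-2}$ \cite{PS}. In contrast,
Ganguly and Winstein \cite{GW} proved exponential decay for $\X$, and a spectral
gap uniform in the number of lines, when $\lambda$ is large. Their proof uses the
separation of scales between consecutive lines, which disappears as
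$\lambda\downarrow1$. For that regime they suggested in \cite[Section 1.4.4]{GW}
that the top $O((\lambda-1)^{-1})$ lines should resemble the system with equal
tilts, and that correlations should decay on the scale $(\lambda-1)^{-1/3}$. The
bound available there, from \cite{CG}, is slower than any power of $t$.

We determine the limit of $\X$ both on the unit time scale and on the scale
$(\lambda-1)^{-1/3}$. The top few lines do behave as if the tilts were equal. On
the longer scale the variation of the tilts survives, and gives the limiting field
a mass.

\subsection{Setup}

Let $\A_+^n=\{\x\in\R^n:x^1>\dots>x^n>0\}$. By $n$ lines with \emph{tilts}
$b_1,\dots,b_n$ and a given floor on $[\ell,r]$, we mean $n$ independent standard
Brownian bridges, conditioned to stay ordered and above the floor, and reweighted
by $\exp(-\sum_ib_i\int_\ell^rX^i(t)\,dt)$. Following \cite{GW}, we take
\[
 a_i=2\lambda^{i-1}.
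\]
With these tilts, zero boundary values and the floor at zero, the ensemble converges
as $[\ell,r]\uparrow\R$ to a stationary reversible diffusion $\X_n$ in $\A_+^n$. We
write $\gamma_n^\lambda$ for the spectral gap of its generator. As $n\to\infty$,
$\X_n$ increases stochastically to the $\lambda$-tilted line ensemble
$\X=\X_\infty$. These ensembles have the \emph{Gibbs property}: given everything
else, the top $m$ lines on an interval have tilts $a_1,\dots,a_m$ and floor
$X^{m+1}$. See \cite[Section 2]{CG} for these facts.

Our large parameter is $N=1/\log\lambda$, and the $i$th line has \emph{depth}
$u_i=(i-1)/N$, so that $a_i=2e^{u_i}$. The limit shape is described by
\begin{equation}\label{eq:shape}
 \rho(u)=\Big(\frac{6}{\pi^2}(e^u-1)\Big)^{1/3},\qquad
 \sz(u)=\int_u^\infty\frac{dw}{\rho(w)},\qquad
 \bar x^i=N^{2/3}\sz(u_i).
\end{equation}
Its upper edge is given by a beta integral:
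\[
 \fc=\sz(0)=\frac{2\pi}{\sqrt3}\Big(\frac{\pi^2}{6}\Big)^{1/3}=4.28\ldots
\]

Throughout, $N$ is large, and the constants $C,c>0$ do not depend on $N$ or $n$. We
write $A\prec B$ if for every $\eta>0$ we have $A\le N^\eta B$ for all large $N$,
uniformly in $n$ and in the line indices involved. An event has \emph{overwhelming
probability} if, with the same uniformity, it fails with probability $O(N^{-D})$ for
every $D$. We use $|\cdot|$ for the Euclidean norm and $\|\cdot\|_p$ for the $L^p$
norm of a random variable.

\subsection{Results}

\subsubsection{Convergence to the Airy line ensemble}

Let $\cA=(\cA^1>\cA^2>\cdots)$ be the stationary Airy line ensemble, normalized so
that $\cA^1$ is the $\mathrm{Airy}_2$ process.

\begin{theorem}[Airy limit]\label{thm:airy}
As $\lambda\downarrow1$,
\[
 \Big(X^i(t)-\fc(\lambda-1)^{-2/3}\Big)_{i\ge1,\,t\in\R}
 \ \Longrightarrow\
 \Big(2^{-2/3}\cA^i(2^{1/3}t)\Big)_{i\ge1,\,t\in\R}
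\]
in the topology of uniform convergence on compact sets. Moreover, for fixed
$k,T,\eta>0$ and $\lambda$ close enough to $1$, the two sides can be coupled so
that their difference has $L^1$ norm at most $(\lambda-1)^{1/6-\eta}$ for every
$i\le k$ and $|t|\le T$.
\end{theorem}

Lines at every depth contribute to the height of the top line, so the theorem
requires control of the entire stack. This is provided by the next result. For an
integer $K\ge1$ let $I_K=\{i:KN<i\le(K+1)N\}$. We set $X_n^i=0$ for $i>n$.

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $8N\log N\le n\le\infty$. Then $\|X_n^i(0)-\bar x^i\|_2\prec i^{-1/3}$ for
$i\le N$, and uniformly in $K\ge1$,
\[
 \cD(K)\coloneqq\Big(\frac1{\#I_K}\sum_{i\in I_K}\|X_n^i(0)-\bar x^i\|_2^2\Big)^{1/2}
 \prec N^{-1/3}e^{-K/6}.
\]
\end{theorem}

Note that $i^{-1/3}$ is the order of the distance between $\bar x^i$ and
$\bar x^{i+1}$.

\subsubsection{The Gaussian field}

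Consider the operator
\[
 \mathcal Sv=-\pi^2(\rho^4v')'\quad\text{on }L^2(0,\infty),\qquad (\rho^4v')(0)=0.
\]
More precisely, $\mathcal S$ is the inverse of the integral operator with kernel
$g(u\vee u')$, where $g(u)=\int_u^\infty(\pi^2\rho^4)^{-1}$. This integral operator
is Hilbert--Schmidt and positive definite, and its kernel is positive. So there is
an orthonormal basis $(v_j)$ with $\mathcal Sv_j=\omega_j^2v_j$, where
$0<\omega_1<\omega_2\le\cdots$ and $v_1$ is positive and decreasing. Numerically,
$\omega_1\approx2.4$. For a test function $\varphi$ define
\[
 \Phi^N_t(\varphi)=N^{-2/3}\sum_{i\ge1}\varphi(u_i)\big(X^i(N^{1/3}t)-\E X^i(0)\big).
\]

\begin{theorem}[Gaussian limit]\label{thm:gauss}
As $\lambda\downarrow1$, the processes $t\mapsto\Phi^N_t(\varphi)$ converge in law,
uniformly on compact sets and jointly for finitely many
$\varphi\in C_c([0,\infty))$, to the centered Gaussian processes with
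\[
 \Cov[\Phi_s(\varphi),\Phi_t(\tilde\varphi)]
 =\sum_{j\ge1}\frac{e^{-\omega_j|t-s|}}{2\omega_j}
 \langle\varphi,v_j\rangle\langle\tilde\varphi,v_j\rangle .
\]
\end{theorem}

\begin{remark}[The mass]
The field $\Phi$ has action
$\frac12\iint[(\partial_t\Phi)^2+\pi^2\rho^4(\partial_u\Phi)^2]\,du\,dt$. The
coordinate $\sigma=\int_0^u(\pi\rho^2)^{-1}$ ranges over a bounded interval, and
$\partial_\sigma^2\rho=2e^u\rho^2$. In terms of the height function
$\mathsf h=\rho\Phi$, the action becomes
\[
 \frac\pi2\iint\big[|\nabla\mathsf h|^2+2e^u\rho(u)\,\mathsf h^2\big]\,d\sigma\,dt .
\]
Thus $\mathsf h$ is a free field on a strip with squared mass $2e^u\rho(u)$. The
fields obtained for free fermions \cite{DL} and for Airy line ensembles
\cite{DFZ,GZ} are massless.
\end{remark}

\subsubsection{The spectral gap and the rate of correlation decay}

\begin{theorem}[Sharp asymptotics of the gap]\label{thm:gap}
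There is $c>0$ such that, as $\lambda\downarrow1$ and uniformly in $n\ge8N\log N$,
\[
 \gamma_n^\lambda=\omega_1(\lambda-1)^{1/3}\big(1+O((\lambda-1)^c)\big).
\]
For each $\lambda$ close enough to $1$, the limit
$\gamma^\lambda=\lim_{n\to\infty}\gamma_n^\lambda$ exists, and there is
$A_\lambda\in(0,\infty)$ such that
\[
 \Cov[X^1(0),X^1(t)]=(A_\lambda+o(1))\,e^{-\gamma^\lambda t}\qquad\text{as }t\to\infty.
\]
\end{theorem}

This proves the prediction of \cite{GW} and identifies the constant. It does not
follow from Theorem \ref{thm:gauss}, which leaves room for a slower mode that is
nearly orthogonal to all linear statistics. We do not determine the asymptotics of
$A_\lambda$.

\subsection{Proof ideas}

\subsubsection{A self-consistent potential}

The $m$-line ensemble is governed by the operator $-\frac12\Delta+\sum_ia_ix^i$. We
construct a concave function $U$ with $U'(\bar x^i)=a_i$. Up to a constant, the
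operator is then the Hamiltonian of free fermions in the potential $U$, plus a
\emph{nonnegative} potential $W$ which vanishes at $(\bar x^i)$. The shape
\eqref{eq:shape} is chosen so that the free fermions also concentrate at
$(\bar x^i)$. Using them as a trial state shows that both parts of the energy are
small in the true ground state.

\subsubsection{Cutting the stack}

The energy bound grows exponentially with the depth $m/N$, so it says nothing about
infinitely many lines. However, if some line is nearly flat, the lines above it are
close to a finite ensemble above a wall. The energy bound for that ensemble shows
that a line somewhat higher up is nearly flat. We iterate, starting from a depth at
which the lines are almost zero. To remove the boundary conditions in time we add a
very flat parabola, so that no mixing estimate is needed. A last comparison of the
same kind proves Theorem \ref{thm:airy}. Deducing edge statistics from rigidity and
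a monotone sandwich is an idea we take from Aggarwal and Huang \cite{AH1}.

\subsubsection{Approximate eigenfunctions and the gap}

A double commutator calculation shows that $\Phi^N_0(v_j)$ is close to an
eigenfunction of the generator. This is a quantitative form of the sum rule method
of many-body physics, and plays the role of the loop equations in \cite{J}. It gives
Theorem \ref{thm:gauss}. To exclude slower modes, we show that the diffusion
preserves the weak majorization order. The gradient of a first eigenfunction is
then a decreasing sequence at every point. Together with a dimension-free Harnack
inequality, this forces the eigenfunction to correlate with $\Phi^N_0(v_1)$.

\section{Inputs from the literature}\label{sec:inputs}

We first list the known facts that we use. Section \ref{sec:apriori} then derives
two a priori bounds from them.

\subsection{The diffusion and its generator}

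For positive tilts $\bb=(b_1,\dots,b_n)$, let $H_\bb=-\frac12\Delta+\bb\cdot\x$ on
$\A_+^n$ with Dirichlet boundary conditions. Its spectrum is discrete. The lowest
eigenvalue $\se(\bb)$ is simple, and has a positive normalized eigenfunction $\psi$
which decays faster than exponentially. The stationary ensemble with tilts $\bb$ is
the diffusion
\[
 d\X_n=\nabla\log\psi(\X_n)\,dt+d\mathbf B,
\]
which never leaves $\A_+^n$ and is reversible for $\psi^2\,d\x$; see \cite{IVW,DLZ}.
Its generator is $\sL=-\psi^{-1}(H_\bb-\se(\bb))\psi$, and we write $\sP_t=e^{t\sL}$.
We will often use the identity
\begin{equation}\label{eq:form}
 \langle F\psi,(H_\bb-\se(\bb))G\psi\rangle=\tfrac12\E[\nabla F\cdot\nabla G].
\end{equation}

\subsection{Monotonicity, scaling and shifts}\label{sec:mono}

The lines increase stochastically if the boundary values or the floor are raised, or
if the tilts are lowered \cite[Lemma 1.4]{CIW1}. If $\bZ$ has tilts $b_i$, then
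$r\bZ(t/r^2)$ has tilts $r^{-3}b_i$ by Brownian scaling, and $\bZ(t)+\theta t^2$ has
tilts $b_i+2\theta$ by the Girsanov theorem \cite{FS,CIW1}. In both cases the floor
is transformed along with the lines.

\subsection{Log-concavity and continuity}

The function $\psi$ is log-concave, since the domain and the potential are convex
\cite[Theorem 6.1]{BL}. Hence $\X_n(0)$ has a log-concave law, and so do the
finite-dimensional marginals of $\X(0)$. (See \cite{BKM} for log-concavity in
related ensembles.) Borell's lemma \cite{Bor} states that for a log-concave vector
$\xi$ and a seminorm $q$,
\begin{equation}\label{eq:borell}
 \P[q(\xi)\le r]\ge\tfrac34\quad\Longrightarrow\quad
 \P[q(\xi)>sr]\le Ce^{-cs}\ \text{ for all }s\ge0,
\end{equation}
with universal constants. In particular $\|q(\xi)\|_4\le C\|q(\xi)\|_1$.

By the forward--backward decomposition of a stationary reversible diffusion
\cite{LZ}, for a unit vector $\bc$ the process $\bc\cdot(\X_n(s)-\X_n(0))$ on
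$[0,t]$ is the average of two standard Brownian motions. Therefore
\begin{equation}\label{eq:modulus}
 \P\Big[\sup_{0\le s\le t}|\bc\cdot(\X_n(s)-\X_n(0))|>r\Big]\le4e^{-r^2/2t}.
\end{equation}
This holds for all tilts, and passes to weak limits.

\subsection{The Airy line ensemble}\label{sec:airyinputs}

The ensemble $2^{-1/2}(\cA(t)-t^2)$ has the Gibbs property with zero tilts
\cite{CH}. Hence $2^{-2/3}\cA(2^{1/3}t)$ has the Gibbs property with all tilts equal
to $2$. It is the limit, after vertical shifts, of the stationary $n$-line ensembles
with these tilts \cite{DS}. For $r\ge2$, the number of $i$ with $\cA^i(0)>-r$ has
mean $\frac2{3\pi}r^{3/2}+O(1)$ and variance $O(\log r)$ \cite{Sos}. Finally, in a
determinantal process with a Hermitian kernel, the number of points in a set is a
sum of independent Bernoulli variables, whose parameters are the eigenvalues of the
restricted kernel \cite{HKPV}. So Bernstein's inequality applies to such counts.

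\subsection{A priori bounds}\label{sec:apriori}

\begin{lemma}[Heights]\label{lem:height}
For any positive tilts and $k\le n$, we have
$\|X_n^k(0)-X_n^{k+1}(0)\|_2\le C(b_1+\dots+b_k)^{-1/3}$. For the tilts $a_i$ and
all $n\le\infty$, it follows that
\[
 \|X_n^i(0)\|_2\le C\bar x^i\le CN^{2/3}e^{-i/3N}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:height}]
Let $d=x^k-x^{k+1}$, $R>0$ and $F=\min\{1,(d/R-1)_+\}$. By \eqref{eq:form}, the form
$H_\bb-\se(\bb)$ is at most $R^{-2}$ at $F\psi$. This function is supported on
$\{d\ge R\}$, so its translate by $-R$ in the first $k$ coordinates is still in the
form domain. The translation lowers the form by $R(b_1+\dots+b_k)\E F^2$. As the
form is nonnegative,
\[
 \P[d\ge2R]\le R^{-3}(b_1+\dots+b_k)^{-1},
\]
which proves the first claim. For the second, use $a_1+\dots+a_k\ge N(e^{k/N}-1)$
and sum over $k\ge i$.
\end{proof}

\begin{lemma}[Linear statistics]\label{lem:subg}
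Let $n\le\infty$, let $\bc$ be a unit vector, and set
$Z=\bc\cdot(\X_n(0)-\E\X_n(0))$. Then $\log\E e^{\theta Z}\le CN^{1/3}\theta^2$ for
$|\theta|\le N^{1/3}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:subg}]
We may assume that $n<\infty$ and $\theta>0$. By perturbation theory $\se$ is
smooth, with $\partial_i\se(\bb)=\E_\bb X_n^i(0)$. This mean is decreasing in each
$b_j$ and homogeneous of degree $-1/3$. So the symmetric matrix $G=-\nabla^2\se(\bb)$
has nonnegative entries, and $(G\bb)_i=\frac13\E_\bb X_n^i(0)$. If $b_i\ge a_i/2$
for all $i$, then monotonicity, scaling and Lemma \ref{lem:height} give
\[
 \bc\cdot G\bc\le\sum_{i,j}G_{ij}c_i^2\frac{b_j}{b_i}
 =\sum_ic_i^2\,\frac{\E_\bb X_n^i(0)}{3b_i}\le CN^{2/3}.
\]
By Taylor's formula, the inequality $H_{\ba-s\bc}\ge\se(\ba-s\bc)$ therefore implies
\[
 sZ\le H_\ba-\se(\ba)+CN^{2/3}s^2\qquad(0\le s\le1)
\]
as quadratic forms. As in \cite{GLWY}, we test this on $e^{\theta Z/2}\psi$. By
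\eqref{eq:form},
$s\,\partial_\theta\log\E e^{\theta Z}\le\theta^2/8+CN^{2/3}s^2$. Take
$s=\theta N^{-1/3}$ and integrate in $\theta$.
\end{proof}

\section{Rigidity}\label{sec:rigid}

In this section we prove Theorem \ref{thm:rigid}. From now on $n\ge8N\log N$, and we
drop the subscript $n$. The value $n=\infty$ is allowed until Section \ref{sec:gap}.

\subsection{Proof via cutting the stack}

The proof has two inputs. The first says that the lines above a nearly flat line
hardly depend on what is below it. Call a stationary process
$\bZ=(Z^1,\dots,Z^{m+1})$ \emph{regular with tilts $b_1,\dots,b_m$} if all
$b_i\ge2$, its top $m$ lines have the Gibbs property with these tilts and floor
$Z^{m+1}$, and each line satisfies \eqref{eq:modulus} and $\|Z^i(0)\|_2\le N$.

\begin{lemma}[Comparison]\label{lem:compare}
Let $\theta\in[N^{-100},10^{-2}]$ and $y,\delta\in[0,N]$. Let $\bZ$ and $\tilde\bZ$
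be regular, with tilts satisfying $|b_i-\tilde b_i|\le\theta\tilde b_i$. Suppose that
$Z^{m+1}(0)$ and $\tilde Z^{m+1}(0)$ are within $\delta$ of $y$ with overwhelming
probability. Then there is a coupling such that, for all $i\le m$ and $|t|\le N$,
\begin{equation}\label{eq:compare}
 \E|Z^i(t)-\tilde Z^i(t)|\le
 C\big(\delta+\theta\,\E|\tilde Z^i(0)-y|+\theta t^2+\sqrt{\theta|t|}+N^{-10}\big).
\end{equation}
\end{lemma}

The second input concerns the $m$-line ensemble with its wall raised to the expected
position of the next line,
\[
 \Y=\X_m+\bar x^{m+1},\qquad N\le m\le8N\log N .
\]

\begin{proposition}[Rigidity above a flat wall]\label{prop:flat}
\begin{enumerate}
\item[(a)] If $K\ge1$, $I_K\subseteq[1,m]$ and $m/N\le K+\log N$, then
\[
 \Big(\frac1{\#I_K}\sum_{i\in I_K}\|Y^i(0)-\bar x^i\|_2^2\Big)^{1/2}
 \prec N^{-1/3}e^{-K/3}\,e^{(m/N-K)/3}.
\]
\item[(b)] If $m\le3N$, then $\|Y^i(0)-\bar x^i\|_2\prec i^{-1/3}$ for $i\le N$.
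\end{enumerate}
\end{proposition}

These are proved in Sections \ref{sec:parabola} and \ref{sec:fermions}. We first
combine them.

Given $2\le K\le7\log N$, choose $m$ with $m+1\in I_K$ and
$\|X^{m+1}(0)-\bar x^{m+1}\|_2\le\cD(K)$. By \eqref{eq:borell} and Lemma
\ref{lem:height}, we may apply Lemma \ref{lem:compare} to $\X$ and $\Y$ with
$y=\bar x^{m+1}$, $\delta=\cD(K)\log^2N$ and $\theta=N^{-100}$. This gives a coupling
with
\begin{equation}\label{eq:cut}
 \E|X^i(t)-Y^i(t)|\le C\cD(K)\log^2N+CN^{-10}\qquad(i\le m,\ |t|\le N).
\end{equation}
We refer to this as \emph{cutting at depth $K$}. By \eqref{eq:borell}, the $L^1$ and
$L^2$ norms of $X^i(0)-\bar x^i$ are comparable, and likewise for $\Y$. So
\eqref{eq:cut} transfers $L^2$ bounds in both directions.

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
For $K\ge6\log N$, Lemma \ref{lem:height} gives
$\cD(K)\le CN^{2/3}e^{-K/3}\le CN^{-1/3}e^{-K/6}$. Fix $\eta\in(0,\frac12)$ and put
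$d=\lceil\eta\log N\rceil$. For $K<6\log N$, cut at depth $K+d$ and apply
Proposition \ref{prop:flat}(a). For large $N$ we obtain
\[
 \cD(K)\le C\cD(K+d)\log^2N+N^{-1/3+\eta}e^{-K/6}.
\]
After at most $6/\eta+1$ iterations the depth is at least $6\log N$. Thus
$\cD(K)\le N^{-1/3+2\eta}e^{-K/6}$ for large $N$, which is the second claim. For the
first, cut at depth $2$ and use Proposition \ref{prop:flat}(b). The error in
\eqref{eq:cut} is now $\prec N^{-1/3}\le i^{-1/3}$.
\end{proof}

\subsection{Comparison via parabolic shifts}\label{sec:parabola}

\begin{proof}[Proof of Lemma \ref{lem:compare}]
Shift both ensembles so that $y=0$. Put $T=N^{60}$ and $\delta'=\delta+N^{-10}$. By
stationarity, a union bound over a grid of mesh $N^{-30}$, and \eqref{eq:modulus},
both floors stay in $[-\delta',\delta']$ throughout $[-2T,2T]$ with overwhelming
probability. Define
\[
 \bZ_\pm(t)=r_\pm\tilde\bZ(t/r_\pm^2)\pm(\theta t^2+3\delta'),\qquad
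 r_\pm=(1\mp2\theta)^{-1/3}.
\]
By Section \ref{sec:mono}, these have tilts $(1\mp2\theta)\tilde b_i\pm2\theta$.
Since $\tilde b_i\ge2$, the tilts of $\bZ_+$ are at most $b_i$, and those of $\bZ_-$
are at least $b_i$.

With overwhelming probability, the floor of $\bZ$ lies between those of $\bZ_-$ and
$\bZ_+$ on $[-T,T]$. Since $\theta T^2\ge N^{20}$, Chebyshev's inequality for the
top and bottom lines shows that the values at $\pm T$ are ordered in the same way,
except with probability $CN^{-30}$. Sample these boundary data first. When they are
ordered, couple the lines on $[-T,T]$ monotonically. By the Cauchy--Schwarz
inequality we obtain two couplings in which, respectively,
\[
 \E(Z^i(t)-Z^i_+(t))_+\le N^{-10}\qquad\text{and}\qquad
 \E(Z^i_-(t)-Z^i(t))_+\le N^{-10}
\]
for $|t|\le N$. The second gives $\E Z^i(t)\ge\E Z_-^i(t)-N^{-10}$. So in the first,
\[
 \E|Z^i(t)-Z_+^i(t)|\le\E Z^i_+(t)-\E Z^i_-(t)+3N^{-10}.
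\]
Finally, by \eqref{eq:modulus}, $\E|Z^i_\pm(t)-\tilde Z^i(t)|$ is bounded by the
right side of \eqref{eq:compare}.
\end{proof}

\subsection{Comparison with free fermions}\label{sec:fermions}

Define $\sU:(0,\infty)\to\R$ by $\sU(\sz(u))=-\frac{\pi^2}2\rho(u)^2$ for $u\ge0$,
and $\sU(z)=2(z-\fc)$ for $z\ge\fc$. Then $\sU'(\sz(u))=\pi^2\rho^2\rho'=2e^u$. Hence
$U(x)=N^{2/3}\sU(N^{-2/3}x)$ is concave, with $U'\ge2$ and
\begin{equation}\label{eq:U}
 U'(\bar x^i)=a_i,\qquad -U''(N^{2/3}\sz(u))=2N^{-2/3}e^u\rho(u).
\end{equation}
The self-consistency of the shape is the further identity
\begin{equation}\label{eq:selfcons}
 \bar\cN(\bar x^i)=i-1,\qquad\text{where}\qquad
 \bar\cN(x)=\frac1\pi\int_x^\infty\sqrt{2U_-}\,.
\end{equation}

Let $y=\bar x^{m+1}$, and note that $U\ge-N^7$ on $[y,\infty)$. Let
$h=-\frac12\partial^2+U$ on $(y,\infty)$ with a Dirichlet condition at $y$. Denote
its eigenvalues by $\epsilon_1<\epsilon_2<\cdots$ and its negative part by
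$h_-\ge0$. We identify functions on $\A_+^m+y$ with antisymmetric functions on
$(y,\infty)^m$. Up to an additive constant, the operator governing $\Y$ is then
$\cT+W$, where
\[
 \cT=\sum_{i=1}^mh_{x^i}+\tr h_-,\qquad
 W=\sum_{i=1}^mw_i(x^i),\qquad w_i(x)=\int_{\bar x^i}^x(a_i-U').
\]
In $W$ the coordinates are listed in decreasing order. Each $w_i$ is convex and
nonnegative by \eqref{eq:U}. A normalized antisymmetric $\Psi$ has a one-particle
density matrix $\Gamma$ with $0\le\Gamma\le1$ and trace $m$. If $\Gamma_{jj}$ are its
diagonal entries in the eigenbasis of $h$, then
\begin{equation}\label{eq:T}
 \langle\Psi,\cT\Psi\rangle=\sum_{\epsilon_j<0}|\epsilon_j|(1-\Gamma_{jj})
 +\sum_{\epsilon_j\ge0}\epsilon_j\Gamma_{jj}\ \ge0 .
\end{equation}
Let $\cN(x)$ be the number of particles above $x$. Let $\Psi_0$ be the Slater
determinant of the first $m$ eigenfunctions of $h$.

\begin{lemma}[Counting particles]\label{lem:count}
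For $x>y$ and particles distributed according to $\Psi^2$,
\[
 \E|\cN(x)-\bar\cN(x)|\le C\big(\log N+N^{1/3}\langle\Psi,\cT\Psi\rangle\big).
\]
Moreover $\langle\Psi_0,\cT\Psi_0\rangle\le CN^{-1/3}\log^2N$, and under $\Psi_0^2$ we
have $|\cN(x)-\bar\cN(x)|\le C\log^2N$ with overwhelming probability.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:count}]
For $x\ge y$ and $|E|\le1$, let $\nu_x(E)$ be the number of Dirichlet eigenvalues of
$-\frac12\partial^2+U$ on $(x,\infty)$ below $E$. We claim that
\begin{equation}\label{eq:weyl}
 \nu_x(E)=\frac1\pi\int_x^\infty k+O(\log N),\qquad k=\sqrt{2(E-U)_+}.
\end{equation}
Indeed, $\nu_x(E)$ counts the zeros in $(x,\infty)$ of the solution at energy $E$
which vanishes at $x$. On $\{E-U\ge1\}$, its Pr\"ufer angle satisfies
$\vartheta'=k+\frac{k'}{2k}\sin2\vartheta$. The last term integrates to $O(\log N)$
because $k$ is monotone. The interval $\{0\le E-U\le1\}$ has length at most
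$\frac12$ and contains $O(1)$ zeros. There is at most one zero beyond it.

The derivative in $E$ of the integral in \eqref{eq:weyl} is at most $CN^{1/3}$,
since $U'\ge2$. For $x=y$ it is also at least $cN^{1/3}$, since $U'\le2e$ on
$[N^{2/3}\sz(1),\infty)$. Together with \eqref{eq:selfcons}, this shows that $h$ has
$m+O(\log N)$ negative eigenvalues, that $O(\log N)$ eigenvalues lie in
$[-N^{-1/3},N^{-1/3}]$, and that $|\epsilon_m|\le CN^{-1/3}\log N$. The bound on
$\langle\Psi_0,\cT\Psi_0\rangle$ follows from \eqref{eq:T}.

Now fix $x>y$, and let $h'$ be $h$ with an additional Dirichlet condition at $x$.
Each operator has at most $CN\log N$ eigenvalues below $1$. So some
$\mu\in[0,N^{-1/3}]$ is at distance at least $N^{-3}$ from both spectra. Let $\Pi$
and $\Pi'$ be the spectral projections of $h$ and $h'$ below $\mu$. The resolvents
of $h$ and $h'$ differ by an operator of rank at most one, whose trace norm is
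therefore at most twice the inverse distance to the spectra. Integrate around the
square of side $2N^8$ whose right side has midpoint $\mu$. This gives
$\tr|\Pi-\Pi'|\le C\log N$. Using \eqref{eq:T} for the eigenvalues outside
$[-N^{-1/3},N^{-1/3}]$, we deduce that
\begin{equation}\label{eq:excitations}
 \tr[\Pi'(1-\Gamma)+(1-\Pi')\Gamma]
 \le C\log N+N^{1/3}\langle\Psi,\cT\Psi\rangle .
\end{equation}

The projection $\Pi'$ commutes with $J=\mathbf 1_{(x,\infty)}$. Put $Q=J\Pi'$ and
$Q'=J(1-\Pi')$. Then $\cN(x)=\cN_Q+\cN_{Q'}$, where $\cN_Q$ and $\cN_{Q'}$ are the
commuting operators which count particles in the ranges of $Q$ and $Q'$. By
antisymmetry $\cN_Q\le\tr Q$. Hence
\[
 \E|\cN(x)-\tr Q|\le\langle\Psi,(\tr Q-\cN_Q+\cN_{Q'})\Psi\rangle
 =\tr[Q(1-\Gamma)+Q'\Gamma],
\]
and this is bounded by \eqref{eq:excitations}. Since
$\tr Q=\nu_x(\mu)=\bar\cN(x)+O(\log N)$, the first claim follows.

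Under $\Psi_0^2$ the particles are determinantal with kernel $\Gamma$. With
$A=J\Gamma J$, we have $A(1-A)\le A$ and $A(1-A)\le1-A$, so
\[
 \Var\cN(x)=\tr A(1-A)\le\tr[Q(1-\Gamma)+Q'\Gamma]\le C\log^2N .
\]
Bernstein's inequality gives the last claim.
\end{proof}

To pass from counts to positions, put $s_i=(N(e^{i/N}-1))^{-1/3}$. For integers
$1\le\ell\le N$, the definition \eqref{eq:shape} gives
\begin{equation}\label{eq:spacing}
 \bar x^{(i-\ell)\vee1}-\bar x^{i+\ell}\le C\ell s_i .
\end{equation}
If $|\cN-\bar\cN|<\ell$ at $\bar x^{i+\ell}$, or if $i+\ell>m$, then
$x^i>\bar x^{i+\ell}$. If $i>\ell$ and $|\cN-\bar\cN|<\ell$ at $\bar x^{i-\ell}$,
then $x^i\le\bar x^{i-\ell}$.

\begin{lemma}[Energy bound]\label{lem:energy}
The lowest eigenvalue $\cE_m$ of $\cT+W$ satisfies $0\le\cE_m\prec N^{-1/3}e^{2m/3N}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
We use $\Psi_0$ as a trial state. By Lemma \ref{lem:count}, only the mean of $W$
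remains to be bounded. For $j\le m$ we have $U-\epsilon_j\ge1$ beyond $\bar x^1+1$.
There the $j$th eigenfunction decreases by a factor of at least $e^r$ over any
distance $r$. So $\P[x^1>\bar x^1+1+r]\le me^{-2r}$. Combine this with Lemma
\ref{lem:count} and \eqref{eq:spacing}, for $\ell$ of order $\log^2N$. With
overwhelming probability, for all $i\le m$,
\[
 |x^i-\bar x^i|\le Cs_i\log^3N\qquad\text{and}\qquad
 |a_i-U'(x^i)|\le Ca_iN^{-1}\log^2N .
\]
The product of these two quantities bounds $w_i(x^i)$. On this event,
\[
 W\prec N^{-1}\sum_{i\le m}a_is_i\le CN^{-1/3}e^{2m/3N}.
\]
The complementary event contributes negligibly, since $W\le N^C(1+x^1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Both $\cT$ and $W$ are nonnegative, so each has mean at most $\cE_m$ in the ground
state.

(a) By \eqref{eq:U}, $-U''\ge cN^{-2/3}e^{4K/3}$ to the left of
$N^{2/3}\sz(K-\frac12)$. Hence for $i\in I_K$,
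\[
 w_i(x)\ge cN^{-2/3}e^{4K/3}\min\big\{|x-\bar x^i|,\ N^{2/3}e^{-K/3}\big\}^2 .
\]
With probability at least $\frac34$ we have $w_i(Y^i(0))\le4\E w_i(Y^i(0))\le4\cE_m$.
Our assumption on $m$ gives $\cE_m\prec N^{1/3}e^{2K/3}$, so on this event the
minimum is attained by its first argument. By \eqref{eq:borell},
\[
 \|Y^i(0)-\bar x^i\|_2^2\le CN^{2/3}e^{-4K/3}\,\E w_i(Y^i(0)).
\]
Average over $i\in I_K$ and apply Lemma \ref{lem:energy}.

(b) Now $\cE_m\prec N^{-1/3}$. By Lemma \ref{lem:count} there is an integer
$\ell\prec1$ with $\P[|\cN(x)-\bar\cN(x)|\ge\ell]\le\frac18$ for all $x>y$. For
$i>\ell$, the claim follows from \eqref{eq:spacing} and \eqref{eq:borell}. For
$i\le\ell$, Lemma \ref{lem:height} gives $\|Y^i(0)-Y^{\ell+1}(0)\|_2\le C\ell^{2/3}$,
which suffices.
\end{proof}

\section{Convergence to the Airy line ensemble}\label{sec:airy}

We now compare $\X$ with the Airy line ensemble directly. We cut at an index which
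is large enough for the line to be nearly flat, and small enough for the tilts above
it to be nearly equal.

\begin{proof}[Proof of Theorem \ref{thm:airy}]
Let $m=\lfloor N^{1/2}\rfloor$. Let $\bZ$ consist of the top $m+1$ lines of $\X$, and
set
\[
 \tilde Z^i(t)=\fc N^{2/3}+2^{-2/3}\cA^i(2^{1/3}t),\qquad i\le m+1 .
\]
Both processes are regular. For $\tilde\bZ$ this follows from Section
\ref{sec:airyinputs}, as \eqref{eq:modulus} and the first bound of Lemma
\ref{lem:height} pass to the limit. The condition on the tilts in Lemma
\ref{lem:compare} holds with $\theta=2m/N$.

Put $y=\fc N^{2/3}-(3\pi m/4)^{2/3}$. Expanding \eqref{eq:shape} at $u=0$ gives
\[
 \bar x^{m+1}=y+O(m^{5/3}/N)=y+O(N^{-1/6}).
\]
Fix a small $\eta>0$ and let $\delta=N^{-1/6+\eta}$. By Theorem \ref{thm:rigid} and
\eqref{eq:borell}, $|Z^{m+1}(0)-y|\le\delta$ with overwhelming probability. The
counting estimates of Section \ref{sec:airyinputs} show that, with overwhelming
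probability,
\[
 |\cA^{m+1}(0)+(3\pi m/2)^{2/3}|\le Cm^{-1/3}\log^2N,
\]
and hence $|\tilde Z^{m+1}(0)-y|\le\delta$. For fixed $i$ and bounded $t$, the right
side of \eqref{eq:compare} is
\[
 O\big(\delta+\theta m^{2/3}+\theta^{1/2}\big)=O(N^{-1/6+\eta}).
\]
Since $N^{2/3}=(\lambda-1)^{-2/3}+O(N^{-1/3})$, this proves the coupling statement,
and so the convergence of finite-dimensional distributions. Tightness follows from
\eqref{eq:modulus}.
\end{proof}

\section{Gaussian fluctuations}\label{sec:gauss}

In this section we prove Theorem \ref{thm:gauss} through the following quantitative
statement, which is also needed for the spectral gap. Here $\Phi^N$ is defined using
$\X_n$, for any $n\in[8N\log N,\infty]$. Constants may depend on the indices $j,k$ of
the modes.

\begin{proposition}[Coupling with Ornstein--Uhlenbeck processes]\label{prop:ou}
One can couple $\X$ with jointly Gaussian centered processes $O_1,O_2,\dots$ such
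that $\|\Phi_t^N(v_j)-O_j(t)\|_2\prec N^{-1/180}$ for $|t|\le N^{2/3}$, and
\[
 \Cov[O_j(s),O_k(t)]=\mathbf 1_{j=k}\frac{e^{-\omega_j|t-s|}}{2\omega_j}+O(N^{-1/4}).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Let $r_J=\varphi-\sum_{j\le J}\langle\varphi,v_j\rangle v_j$. This function is
continuous and decays exponentially, by Lemma \ref{lem:modes} below. Lemma
\ref{lem:subg} gives
\[
 \Var\Phi^N_t(r_J)\le\frac CN\sum_ir_J(u_i)^2\xrightarrow{N\to\infty}C\int_0^\infty r_J^2,
\]
and the limit tends to zero as $J\to\infty$. So Proposition \ref{prop:ou} implies the
convergence of finite-dimensional distributions. Tightness follows from
\eqref{eq:modulus}, since the coefficient vector of $\Phi^N_t(\varphi)$ has norm
$O(N^{-1/6})$.
\end{proof}

\subsection{Proof via approximate eigenfunctions}

Fix $j$, and write $v=v_j$, $\omega=\omega_j$ and $\Omega=\omega N^{-1/3}$. We
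express $v$ as a function of height by setting $V(\sz(u))=v(u)$.

\begin{lemma}[Regularity of the modes]\label{lem:modes}
The function $v$ is continuous, has bounded variation, and satisfies
$|v(u)|\le Ce^{-4u/3}$. The function $V$ belongs to $C^{2,1/2}[0,\fc]$ and solves
\begin{equation}\label{eq:ode}
 2\sU V''+3\sU'V'=\omega^2V\qquad\text{on }(0,\fc].
\end{equation}
\end{lemma}

Cut at depth $K=\lceil\frac1{10}\log N\rceil$, and let $m$, $y=\bar x^{m+1}$ and $\Y$
be as in Section \ref{sec:rigid}. Write $\xi^i=x^i-\bar x^i$ for $i\le m$. Theorem
\ref{thm:rigid}, \eqref{eq:cut} and \eqref{eq:borell} give
\begin{equation}\label{eq:cut2}
 \E|X^i(t)-Y^i(t)|\prec N^{-1/3-1/60}\quad(|t|\le N),\qquad
 \big\||\xi|\big\|_4\prec N^{1/6},
\end{equation}
where $\xi$ is evaluated at $\Y(0)$.

Extend $V$ to a compactly supported $C^{2,1/2}$ function on $\R$, and mollify it at
scale $N^{-1/2}$. This changes it by $O(N^{-1/4})$ in $C^2$, and makes its third
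derivative $O(N^{1/4})$. At $z_*=N^{-2/3}y$ the result has size $O(N^{-2/15})$.
Subtract this value times a fixed smooth cutoff equal to $1$ on $[0,\fc]$. We obtain
$\tilde V\in C_c^\infty(\R)$ with $\tilde V(z_*)=0$. On $[z_*,\fc]$ we have
$|\sU|+|\sU'|\le CN^{1/10}$. So \eqref{eq:ode} gives, for all $z\ge z_*$,
\begin{equation}\label{eq:residual}
 |\tilde V-V|\le CN^{-1/8},\qquad
 |2\sU\tilde V''+3\sU'\tilde V'-\omega^2\tilde V|\le C\big(N^{-1/8}+(z-\fc)_+\big).
\end{equation}
Set $f(x)=\tilde V(N^{-2/3}x)$. Let $F(\x)$ be $\sum_{i\le m}\int_{\bar x^i}^{x^i}f$
minus its mean under the law of $\Y(0)$. Errors will be measured by
\[
 \Lambda=\sum_{i\le m}\big(N^{-1/8}|\xi^i|+N^{-2/3}|\xi^i|^2\big),
 \qquad\text{which satisfies}\qquad\|\Lambda\|_2\prec N^{2/3-1/8}
\]
by \eqref{eq:cut2}.

\begin{proposition}[Approximate eigenfunction]\label{prop:quasi}
The function $F$ is in the domain of the generator $\sL$ of $\Y$, and
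$\|(\sL+\Omega)F\|_2\prec N^{1/3-1/8}$.
\end{proposition}

Lemma \ref{lem:modes} and Proposition \ref{prop:quasi} are proved in the next two
subsections.

\begin{proof}[Proof of Proposition \ref{prop:ou}]
Let $Z(t)=N^{-2/3}F(\Y(N^{1/3}t))$. By It\^o's formula and Proposition
\ref{prop:quasi},
\[
 dZ=(-\omega Z+r)\,dt+N^{-1/2}\sum_{i\le m}f\big(Y^i(N^{1/3}t)\big)\,dB^i,
 \qquad\|r(t)\|_2\prec N^{-1/8}.
\]
Here the $B^i$ are independent two-sided Brownian motions, which do not depend on
$j$. Define
\[
 O_j(t)=N^{-1/2}\sum_{i\le m}v_j(u_i)\int_{-\infty}^te^{-\omega_j(t-s)}\,dB^i(s).
\]
Lemma \ref{lem:modes} gives
$N^{-1}\sum_{i\le m}v_j(u_i)v_k(u_i)=\mathbf 1_{j=k}+O(N^{-1/4})$, so these processes
have the stated covariances. By \eqref{eq:residual},
\begin{equation}\label{eq:fv}
 |f(x)-v(u_i)|\le C\big(N^{-1/8}+N^{-2/3}|x-\bar x^i|\big).
\end{equation}
As $Z$ is stationary, we may solve its equation from time $-\infty$. It\^o's
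isometry and \eqref{eq:cut2} then give $\|Z(t)-O_j(t)\|_2\prec N^{-1/8}$.

By \eqref{eq:fv}, $F(\Y(0))$ differs from $\sum_{i\le m}v(u_i)(Y^i(0)-\E Y^i(0))$ by
at most $C\|\Lambda\|_2$ in $L^2$. We replace $\Y$ by $\X$ using \eqref{eq:cut2},
and bound the terms with $i>m$ by Theorem \ref{thm:rigid}. The result is
$\|\Phi^N_t(v)-O_j(t)\|_1\prec N^{-1/60}$. The $L^4$ norm of this difference is
bounded, by Lemma \ref{lem:subg}. We conclude by the interpolation inequality
$\|\cdot\|_2\le\|\cdot\|_1^{1/3}\|\cdot\|_4^{2/3}$.
\end{proof}

\subsection{Regularity of the modes}

\begin{proof}[Proof of Lemma \ref{lem:modes}]
Let $I(u)=\int_0^uv$. The eigenvalue equation says that $v(\infty)=0$ and
$v'=-\omega^2I/(\pi^2\rho^4)$. Since $|I(u)|\le\sqrt u$, the derivative $v'$ is
integrable and $v$ decays exponentially. So $I$ is bounded, and
$|v|+|v'|\le Ce^{-4u/3}$ for $u\ge1$. As $\partial_z=-\rho\,\partial_u$,
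\begin{equation}\label{eq:Vprime}
 V'=\frac{\omega^2I(u)}{\pi^2\rho^3}=\frac{\omega^2I(u)}{6(e^u-1)}.
\end{equation}
Multiplying by $\pi^2\rho^3$ and differentiating gives \eqref{eq:ode}.
Differentiating \eqref{eq:Vprime} twice shows that $V'''$ is bounded where $u\ge1$.

Near $u=0$, use the variable $s=u^{1/3}$ and put
\[
 p(s)=I(s^3)/s^3=3\int_0^1v((sr)^3)\,r^2\,dr .
\]
Then $\partial_s[v(s^3)]$ equals $s\,p(s)$ times a smooth function of $s$. By
induction $v(s^3)$ and $p(s)$ are smooth on $[0,1]$, and $p'(0)=0$. By
\eqref{eq:Vprime}, $V'$ is a smooth function of $s$ whose derivative vanishes at
$s=0$. Also $\fc-z$ is $s^2$ times a smooth positive function. Hence
$V''=\partial_sV'/\partial_sz$ is smooth in $s$, and so is $\frac12$-H\"older in $z$.
\end{proof}

\subsection{The double commutator}

\begin{proof}[Proof of Proposition \ref{prop:quasi}]
Let $\hat H=\cT+W-\cE_m\ge0$, with ground state $\psi$. We use the notation of
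Section \ref{sec:fermions}. By construction $f(y)=0$, and
\begin{equation}\label{eq:fbounds}
 \|f'\|_\infty\le M\coloneqq CN^{-2/3},\qquad\|f''\|_\infty\le CN^{-4/3},\qquad
 \|f'''\|_\infty\le CN^{-7/4}.
\end{equation}

\emph{Step 1: an exact identity.}
Let $D=\sum_i(f(x^i)\partial_i+\frac12f'(x^i))$, so that $[\hat H,F]=-D$. The
commutator $[\hat H,D]$ is the symmetric form $\mathfrak q$ with
\[
 \mathfrak q(\Psi,\Psi)=\sum_i\int f'(x^i)|\partial_i\Psi|^2
 -\big(\tfrac14f'''(x^i)+a_if(x^i)\big)\Psi^2 .
\]
We claim that if $\hat H\chi=s\chi$ with $s>0$, then
\begin{equation}\label{eq:double}
 s^2\langle\chi,F\psi\rangle=-s\langle\chi,D\psi\rangle=-\mathfrak q(\chi,\psi).
\end{equation}
The first equality is an integration by parts. For the second, note that the unitary
group $e^{\tau D}$ moves every coordinate along the flow of $f$. This flow preserves
the order of the coordinates and fixes $y$. So the group acts strongly continuously
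on the domain of the form $\mathfrak h$ of $\hat H$. Put
$\mathfrak h_\tau=\mathfrak h(e^{\tau D}\cdot,e^{\tau D}\cdot)$. A change of variables
shows that $(\mathfrak h_\tau-\mathfrak h)/\tau\to\mathfrak q$ in norm, as bounded
forms on that domain. The eigenvalue equations give
\[
 (\mathfrak h_\tau-\mathfrak h)(\chi,e^{-\tau D}\psi)=-s\langle\chi,e^{-\tau D}\psi\rangle .
\]
Dividing by $\tau$ and letting $\tau\to0$ proves \eqref{eq:double}.

\emph{Step 2: the kinetic term.}
For a smooth function $g$, define the weighted energy
\[
 \mathfrak t_g(\Psi)=\sum_i\int\tfrac12g(x^i)|\partial_i\Psi|^2
 +\big(gU-\tfrac14g''\big)(x^i)\,\Psi^2 .
\]
Let $\Psi$ be normalized and antisymmetric, and suppose that $g>0$. The IMS
localization identity, together with $h\ge-h_-$ and $\Gamma\le1$, gives
\[
 \mathfrak t_g(\Psi)+\sum_i\int\frac{(g')^2}{8g}(x^i)\,\Psi^2
 =\sum_i\big\langle\sqrt{g(x^i)}\,\Psi,\,h_{x^i}\sqrt{g(x^i)}\,\Psi\big\rangle
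 \ge-\tr(gh_-).
\]
Both $\mathfrak t_g$ and the right side are linear in $g$. Taking $g=1\pm f'/(2M)$,
we find that
\begin{equation}\label{eq:kinetic}
 |\mathfrak t_{f'}(\Psi)+\tr(f'h_-)|
 \le2M\langle\Psi,\cT\Psi\rangle+\frac{m\|f''\|_\infty^2}{8M}.
\end{equation}

\emph{Step 3: the potential term.}
From the definitions,
\[
 -\mathfrak q(\Psi,\Psi)=-2\mathfrak t_{f'}(\Psi)
 +\sum_i\int\big(2Uf'+a_if-\tfrac14f'''\big)(x^i)\,\Psi^2 .
\]
The derivative of $2Uf'+a_if$ is $(2Uf''+3U'f')+(a_i-U')f'$. Since $a_i-U'$ changes
sign only at $\bar x^i$, the integral of the last term from $\bar x^i$ to $x^i$ is at
most $Mw_i(x^i)$ in absolute value. Define
\[
 R=\sum_i\int_{\bar x^i}^{x^i}\big(2Uf''+3U'f'-\Omega^2f\big),
 \qquad\text{so that}\qquad|R|\le CN^{-2/3}\Lambda
\]
by \eqref{eq:residual}. We have shown that, as forms,
\[
 -\mathfrak q=\Omega^2F+R+\text{constant}+\mathfrak r,
\]
where by \eqref{eq:kinetic}
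\[
 \pm\mathfrak r\le4M(\cT+W)+\frac{m\|f''\|_\infty^2}{M}+m\|f'''\|_\infty
 \le CN^{-2/3}(\hat H+1).
\]
The last step uses \eqref{eq:fbounds} and the bound $\cE_m\le1$ from Lemma
\ref{lem:energy}.

\emph{Step 4: conclusion.}
Let $\zeta\perp\psi$ be a normalized finite combination of eigenfunctions, and put
$\chi=(\hat H+\Omega)^{-1}\zeta$. Then
$\langle\chi,(\hat H+1)\chi\rangle\le2\Omega^{-2}$. By \eqref{eq:double}, Step 3 and
polarization,
\[
 |\langle(\hat H-\Omega)\zeta,F\psi\rangle|
 =|\langle\chi,R\psi\rangle+\mathfrak r(\chi,\psi)|
 \le C\Omega^{-1}N^{-2/3}(\|\Lambda\|_2+1)\prec N^{1/3-1/8}.
\]
Since $F\psi\perp\psi$, it follows that $F\psi$ is in the domain of $\hat H$, and
that $(\hat H-\Omega)F\psi$ satisfies the same bound in norm.
\end{proof}

\section{Spectral gap}\label{sec:gap}

In this section we prove Theorem \ref{thm:gap}. We fix a finite $n\ge8N\log N$, and
write $\gamma=\gamma_n^\lambda$ and $Z=\Phi^N_0(v_1)$, viewed as a linear function of
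$\X(0)$. Proposition \ref{prop:ou} gives $\Var Z\ge c$, and
$|\nabla Z|^2\le CN^{-1/3}$. So by \eqref{eq:form},
\begin{equation}\label{eq:upper}
 \gamma\le CN^{-1/3}.
\end{equation}

\subsection{Spectral gap via correlation with a linear statistic}

Consider the cone $\cC=\{\bc\in\R^n:c_1\ge\dots\ge c_n\ge0\}$ and the norm
\[
 \|\x\|_*=\sup\{|\bc\cdot\x|:\bc\in\cC,\ |\bc|\le1\}\le|\x|.
\]
In this section $\xi=\X(0)-\E\X(0)$, and $\Xi=\E\exp(8\sqrt\gamma\,\|\xi\|_*)$. The
following two lemmas are proved in the remaining subsections.

\begin{lemma}[A monotone eigenfunction]\label{lem:eigen}
There is a function $\phi$ with $\sL\phi=-\gamma\phi$ and $\|\phi\|_2=1$ such that
the numbers $q_i=\E[\phi(\X(0))X^i(0)]$ satisfy
\[
 q_1\ge\dots\ge q_n\ge0\qquad\text{and}\qquad
 \sum_ii^{-1/2}q_i\ge\frac{c}{\sqrt\gamma\,\Xi}.
\]
\end{lemma}

\begin{lemma}[Exponential moment]\label{lem:moment}
We have $\Xi\prec1$.
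\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Fix a small $\eta>0$, and put $k_0=\lceil N^{1-\eta}\rceil$ and
$k_1=\lfloor7N\log N\rfloor$. By the two lemmas and \eqref{eq:upper},
$\sum_ii^{-1/2}q_i\ge N^{1/6-\eta/12}$ for large $N$. Note that $q_i\le\|\xi^i\|_2$.
So the terms with $i\le k_0$ contribute $\prec N^{1/6-\eta/6}$ by Theorem
\ref{thm:rigid}, and those with $i>k_1$ contribute at most $1$ by Lemma
\ref{lem:height}. As $q_i$ is decreasing, the remaining terms contribute at most
$Ck_0^{-1/2}\log N\sum_{i\le N}q_i$. Therefore
\begin{equation}\label{eq:overlap}
 \sum_{i\le N}q_i\ge N^{2/3-\eta}.
\end{equation}
Since $v_1$ is positive and decreasing, this gives $\E[\phi Z]\ge v_1(1)N^{-\eta}$.

Let $\kappa(t)=\Cov[\Phi^N_0(v_1),\Phi^N_t(v_1)]$. By reversibility and Proposition
\ref{prop:ou},
\begin{align*}
 \big(e^{-\gamma N^{1/3}}-e^{-\omega_1}\big)^2\,\E[\phi Z]^2
 &\le\|(\sP_{N^{1/3}}-e^{-\omega_1})Z\|_2^2\\
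 &=\kappa(2)-2e^{-\omega_1}\kappa(1)+e^{-2\omega_1}\kappa(0)\prec N^{-1/180}.
\end{align*}
Taking $\eta$ small, we conclude that $\gamma N^{1/3}=\omega_1+O(N^{-1/400})$. This
is the first assertion.

Now fix $\lambda$ close to $1$. By \eqref{eq:overlap}, $q_1\ge N^{-1/2}$. The spectral
theorem and Lemma \ref{lem:subg} give
\[
 N^{-1}e^{-\gamma_n^\lambda t}\le\Cov[X_n^1(0),X_n^1(t)]\le CN^{1/3}e^{-\gamma_n^\lambda t}
 \qquad(t\ge0),
\]
and show that $e^{\gamma_n^\lambda t}\Cov[X_n^1(0),X_n^1(t)]$ is nonincreasing in $t$.
The covariances converge as $n\to\infty$, by monotone convergence. So the same
statements hold for $\X_\infty$, with any limit point of $(\gamma_n^\lambda)$ as the
rate. The limit point $\gamma^\lambda$ is therefore unique, and
$e^{\gamma^\lambda t}\Cov[X_\infty^1(0),X_\infty^1(t)]$ decreases to a positive
limit.
\end{proof}

\subsection{Monotonicity under majorization}

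Let $S_k(\x)=x^1+\dots+x^k$, and write $\x\trianglelefteq\y$ if $S_k(\x)\le S_k(\y)$
for all $k\le n$. In this subsection, ``increasing'' refers to this order. The next
lemma is related to the gap monotonicity of \cite{AH2}, which concerns the dual
order.

\begin{lemma}\label{lem:major}
The semigroup $\sP_t$ maps increasing functions to increasing functions.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:major}]
Let $\delta=2^{-j}t$, let $T$ be an integer multiple of $t$, and let
$p(r)=\beta(r_-)^2$ with $\beta>0$. Given $\z(0)=\x\in\A_+^n$, consider the law of
$(\z(\delta),\z(2\delta),\dots,\z(T))$ with density proportional to $e^{-\mathcal H}$,
where
\[
 \mathcal H=\sum_{s}\Big[\frac{|\z(s)-\z(s-\delta)|^2}{2\delta}+\delta\,\ba\cdot\z(s)
 +\sum_{k=1}^np\big(z^k(s)-z^{k+1}(s)\big)\Big],\qquad z^{n+1}=0 .
\]
The function $\mathcal H$ is uniformly convex and has a Lipschitz gradient. So the
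Langevin dynamics with drift $-\nabla\mathcal H$ converges to this law. Under that
dynamics, the drift of $S_k(s)=S_k(\z(s))$ telescopes to
\[
 \frac1\delta\sum_{s'}\big(S_k(s')-S_k(s)\big)-\delta S_k(\ba)
 -p'\big(2S_k(s)-S_{k-1}(s)-S_{k+1}(s)\big).
\]
Here $s'$ runs over the neighbors of $s$ in $\{0,\delta,\dots,T\}$, and we set $S_0=0$
and $S_{n+1}=S_n$. Since $p'$ is nondecreasing, this drift is nondecreasing in every
variable other than $S_k(s)$, including the frozen values $S_k(\x)$. By the
comparison theorem for cooperative systems, two copies with $\x\trianglelefteq\x'$,
the same initial state and the same noise stay ordered. Hence the laws of $\z(t)$
are stochastically ordered.

Stochastic order is preserved by weak limits. Let $\beta\to\infty$ and then
$\delta\to0$. By dominated convergence under Wiener measure, the law of $\z(t)$
tends to the one with density proportional to
$e^{-tH_\ba}(\x,\z)\,(e^{-(T-t)H_\ba}1)(\z)$. As $T\to\infty$, a multiple of the
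second factor converges to $\psi$ in $L^2$. The limiting law is $\sP_t(\x,\cdot)$.
\end{proof}

We also use the following consequences of log-concavity, the first of which is
Wang's Harnack inequality \cite{W}. For $\x,\y\in\A_+^n$,
\begin{equation}\label{eq:harnack}
 (\sP_tG(\x))^2\le e^{|\x-\y|^2/t}\,\sP_t(G^2)(\y),\qquad
 |\nabla\sP_tG|\le t^{-1/2}\|G\|_\infty .
\end{equation}
The coupling proof of \cite{ATW} applies despite the singular drift. Run two copies
from $\x$ and $\y$ with the same noise. Until they meet, give the first an extra
drift of size $|\x-\y|/t$ towards the second. It stays in $\A_+^n$ by the Girsanov
theorem, and the copies meet by time $t$ because $\log\psi$ is concave. The density
$\mathcal R$ which removes the extra drift satisfies
$\E\mathcal R^2\le e^{|\x-\y|^2/t}$. Both bounds follow from the Cauchy--Schwarz
inequality, applied with $\mathcal R$ and with $\mathcal R-1$ respectively.

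\begin{proof}[Proof of Lemma \ref{lem:eigen}]
Bounded increasing functions span a dense subspace of $L^2(\psi^2d\x)$. So one of
them, say $G$, has a nonzero projection on the eigenspace of $\gamma$. This
projection is the limit of $e^{\gamma t}\sP_t(G-\E G)$ in $L^2$, and also pointwise,
as one sees by applying $\sP_1$. It is increasing by Lemma \ref{lem:major}. Let
$\phi$ be its normalization. Then $\nabla\phi\in\cC$ everywhere. By \eqref{eq:form},
$q_i=\E[\partial_i\phi]/(2\gamma)$, so $(q_i)\in\cC$. Writing $\bc\in\cC$ as a sum of
indicators of initial segments gives
\[
 |\bc|\le\sum_k(c_k-c_{k+1})\sqrt k\le\sum_ii^{-1/2}c_i .
\]
Hence $\sum_ii^{-1/2}q_i\ge\E|\nabla\phi|/(2\gamma)$.

Next we argue as in \cite{Led}. With $G=\operatorname{sgn}\phi$ and $t=1/\gamma$,
\eqref{eq:form} and \eqref{eq:harnack} give
\[
 \gamma e^{-1}\|\phi\|_1=\gamma\,\E[\phi\,\sP_tG]
 =\tfrac12\E[\nabla\phi\cdot\nabla\sP_tG]\le\tfrac12\sqrt\gamma\,\E|\nabla\phi| .
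\]
By H\"older's inequality $\|\phi\|_1\ge\|\phi\|_4^{-2}$. So it remains to show that
$\E\phi^4\le C\Xi^2$.

By Markov's inequality, there is $\y\in\A_+^n$ with
\[
 \sum_{j\ge1}e^{-j}\sP_{j/\gamma}(\phi^2)(\y)\le3\qquad\text{and}\qquad
 \exp\big(8\sqrt\gamma\,\|\y-\E\X(0)\|_*\big)\le3\Xi .
\]
Given $\x\in\A_+^n$, let $\z$ and $\z'$ be the nearest points of $\cC$ to $\x-\y$ and
$\y-\x$. Their Euclidean norms are at most $d=\|\x-\y\|_*$. The polar cone of $\cC$
is $\{S_k\le0\text{ for all }k\}$, so $\x\trianglelefteq\y+\z$ and
$\y\trianglelefteq\x+\z'$. Both $\y+\z$ and $\x+\z'$ lie in $\A_+^n$. For
$t=j/\gamma$, \eqref{eq:harnack} gives
\begin{align*}
 \phi(\x)&\le\phi(\y+\z)=e^j\sP_t\phi(\y+\z)
 \le e^{j+d^2/2t}\,\big(\sP_t(\phi^2)(\y)\big)^{1/2},\\
 -\phi(\x)&\le e^j\sP_t(\phi_-)(\x)
 \le e^{j+d^2/2t}\,\big(\sP_t(\phi_-^2)(\x+\z')\big)^{1/2}
 \le e^{j+d^2/2t}\,\big(\sP_t(\phi^2)(\y)\big)^{1/2}.
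\end{align*}
The last step applies Lemma \ref{lem:major} to the decreasing function $\phi_-^2$.
Taking $j=\lfloor\sqrt\gamma\,d\rfloor+1$, we find that
$|\phi(\x)|\le C\exp(2\sqrt\gamma\,\|\x-\y\|_*)$. Therefore $\E\phi^4\le C\Xi^2$.
\end{proof}

\subsection{The exponential moment}

Rigidity allows us to discard the indices much smaller than $N$, and to examine the
other partial sums only on a sparse grid. Lemma \ref{lem:subg} then controls the
sums on the grid.

\begin{proof}[Proof of Lemma \ref{lem:moment}]
Fix a small $\eta>0$. Put $k_0=\lceil N^{1-\eta}\rceil$, $k_1=\lfloor7N\log N\rfloor$
and $\ell=\lceil N^{1-2\eta}\rceil$. Write $\xi=\xi'+\xi''$, where $\xi''$ keeps the
coordinates in $(k_0,k_1]$, and set $T_k=S_k(\xi'')/\sqrt k$. For $\bc\in\cC$ with
$|\bc|\le1$, summation by parts gives
\[
 |\bc\cdot\xi''|\le\Big(c_{k_0+1}\sqrt{k_0}+\sum_{k_0<k\le k_1}\frac{c_k}{\sqrt k}\Big)
 \max_{k_0<k\le k_1}|T_k|\le2\sqrt{\eta\log N}\max_{k_0<k\le k_1}|T_k|
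\]
for large $N$. If $k>k_0$ and $k'$ is the largest multiple of $\ell$ not exceeding
$k$, then $|T_k|\le|T_{k'}|+\sqrt{\ell/k_0}\,|\xi|$. Hence
\[
 \sqrt\gamma\,\|\xi\|_*\le R+2\sqrt{\gamma\eta\log N}\,\max_{k'}|T_{k'}|,\qquad
 R=\sqrt\gamma\,|\xi'|+2\sqrt{\gamma\eta\log N}\sqrt{\ell/k_0}\,|\xi|,
\]
where $k'$ takes at most $N^{3\eta}$ values.

The variable $R$ is a seminorm of $\xi$. By Theorem \ref{thm:rigid}, Lemma
\ref{lem:height} and \eqref{eq:upper}, $\E R\prec N^{-\eta/6}$. So $\E e^{16R}\le C$
by \eqref{eq:borell}. Each $T_{k'}$ is a centered linear statistic whose coefficient
vector has norm at most $1$. By Lemma \ref{lem:subg} and \eqref{eq:upper},
\[
 \E\exp\Big(32\sqrt{\gamma\eta\log N}\,\max_{k'}|T_{k'}|\Big)
 \le2N^{3\eta}e^{C\eta\log N},
\]
with $C$ independent of $\eta$. The Cauchy--Schwarz inequality now gives
$\Xi\le N^{C\eta}$ for large $N$. As $\eta$ was arbitrary, this proves the lemma, and
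with it Theorem \ref{thm:gap}.
\end{proof}

\end{document}
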